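\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,enumitem,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\Gm{\mathbb{G}_m}
\def\X{\mathcal{X}}
\def\V{\mathcal{V}}
\def\LL{\mathcal{L}}
\def\ay{\mathbf{i}}
\def\HM{H_{\mathrm{Mot}}}
\def\DM{\mathrm{DM}}
\def\dlog{\mathrm{dlog}}
\def\cyc{\mathbb{Q}^{\mathrm{cyc}}}

\begin{document}

\title[Cyclotomic elements on hypergeometric varieties]{Cyclotomic elements in the $K$-theory of\\ Calabi--Yau and hypergeometric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beilinson's conjectures predict nonzero classes in $\HM^{d+1}(X,\QQ(n))$ for all large $n$, where $X$ is a smooth projective $d$-fold over a number field with non-Tate middle cohomology. For $n>d+1$ the regulators of such classes cannot vary in families, and the known examples live on very special varieties. We show that $n-d$ can be arbitrarily large for a class with nonzero regulator on a motive of high Hodge level and full symplectic or orthogonal $\ell$-adic monodromy. We also construct classes with nonzero regulator in $K_6$ and $K_8$ of the quintic threefold $y_1^5+\cdots+y_5^5=y_1\cdots y_5$ over $\QQ$, and their analogues in every dimension.

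The classes live on the fibers of hypergeometric pencils over roots of unity. They come from lifting a Hodge class on the total space along the logarithm sheaf. The obstructions to lifting are odd zeta values multiplied by power sums of the exponents defining the pencil, and we remove as many as we like by solving a Diophantine system.
\end{abstract}
\maketitle

\section{Introduction}\label{S1}

Let $X$ be a smooth projective variety of dimension $d$ over a number field. According to Beilinson \cite{Be1}, the $L$-function of $H^d(X)$ at an integer $n>\frac d2+1$ is governed by the regulator on
$$\HM^{d+1}(X,\QQ(n))\subset K_{2n-d-1}(X)\otimes\QQ .$$
In particular, every irreducible piece of $H^d(X)$ with more than one Hodge type should receive a nonzero regulator class for every such $n$. The first obstacle to this prediction is that one rarely knows how to write down even one class. Symbols of rational functions have weight $n=d+1$. Once the \emph{excess} $n-d-1$ is positive, Griffiths transversality forces the regulator of a family of classes to be locally constant. So in a family with large monodromy the classes must be found one fiber at a time.

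Large excess has been reached for number fields, and by Eisenstein classes on modular varieties and CM elliptic curves \cite{Be2,De}. Excess one occurs in $K_4$ of certain curves \cite{dJ,BLN}, and on the varieties attached by Maillot to exact polynomials \cite{La,Tr}. As far as we know, no class of excess $\geq 2$ has been constructed on a motive with monodromy group $\mathrm{Sp}_4$, such as that of a mirror quintic. More broadly, it has been open whether unbounded excess can be attained outside the modular and CM settings. This paper answers both questions.

The mechanism is already visible in dimension zero. The sums $S_n=\sum_{k\geq0}\binom{2k}{k}16^{-k}(2k+1)^{-n}$ have the classical evaluations (cf.~\cite{ZuI})
$$S_1=\tfrac{\pi}{3},\quad S_2=\tfrac{3\sqrt3}{4}L(\chi_{-3},2),\quad S_3=\tfrac{7\pi^3}{216},\quad S_4=\tfrac{27\sqrt3}{64}L(\chi_{-3},4)+\tfrac{\pi}{12}\zeta(3).$$
The first three have the shape of regulators on the scheme $y_1^2+y_2^2=y_1y_2$, that is, on $\QQ(\sqrt{-3})$. The fourth is spoiled by a multiple of $\zeta(3)$. We shall see that the first three classes exist in all dimensions, and that the term $\zeta(3)$ and its successors can be cancelled.

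\subsection*{(i) Two weights past the symbol}
Put $M=d+2$, and consider the Calabi--Yau $d$-folds of the Dwork pencil
$$Y_\psi\colon\quad y_1^M+\cdots+y_M^M=\psi\,y_1\cdots y_M .$$
Classes of weight $d+1$ in pencils of this kind come from the toric symbol \cite{DK,GK}. At special parameters there are two more.

\begin{thmA}[cf.~Thm.~\ref{tA}]
Let $d\geq1$ and let $\psi$ be any root of unity. For each $n\in\{d+1,d+2,d+3\}$ there is a class in $\HM^{d+1}(Y_\psi,\QQ(n))$, defined over $\QQ(\psi)$, whose Beilinson regulator is nonzero at every complex embedding. In particular, $K_6$ and $K_8$ of the quintic $y_1^5+\cdots+y_5^5=y_1\cdots y_5$ over $\QQ$ contain elements with nonzero regulator in $H^3$.
\end{thmA}

\subsection*{(ii) Arbitrarily many weights past the symbol}
Recall that the \emph{level} of a Hodge structure is the largest $|p-q|$ with $h^{p,q}\neq0$.

\begin{thmB}[cf.~Thm.~\ref{tB}]
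Let $e\geq1$. For infinitely many $d$ there are a smooth projective $d$-fold $X$ over a cyclotomic field, and a direct summand $V$ of $H^d(X)$ in the Hodge and $\ell$-adic realizations, such that:
\begin{itemize}[leftmargin=0.8cm]
\item[\textup{(a)}] for each $n$ with $d+1\leq n\leq d+1+e$, some class in $\HM^{d+1}(X,\QQ(n))$ has a Beilinson regulator with nonzero component in $V$; and
\item[\textup{(b)}] $V$ has level at least $d+2-2e$, and the Zariski closure of the Galois group acting on $V_\ell$ contains $\mathrm{Sp}(V_\ell)$ or $\mathrm{SO}(V_\ell)$.
\end{itemize}
\end{thmB}

Part (b) guarantees that the classes are not obtained, through correspondences, from number fields, curves, or any varieties of dimension below $d+2-2e$ (Remark \ref{rInd}).

\subsection*{Why roots of unity, and why power sums?}
Let $\gamma=(\gamma_0,\dots,\gamma_{d+2})$ be a vector of nonzero integers with sum $0$. We use the following notation throughout:
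\begin{equation}\label{eNot}
r=\#\{i\mid\gamma_i<0\},\quad \kappa=d+3-2r,\quad a=d+2-r,\quad p_k=\textstyle\sum_i\gamma_i^k .
\end{equation}
We always assume $d\geq1$ and $\kappa\geq2$. The entries of $\gamma$ are then not symmetric about $0$, so there is a least odd integer $m$ with $p_m\neq0$, and $m\geq3$. In \S\ref{S3} we compactify the hypergeometric variety
$$\textstyle\sum_i x_i=0,\qquad \prod_i x_i^{\gamma_i}=t$$
of \cite{BCM} to a projective $d$-fold $X_t$, smooth for $t\neq0,c$, where $c=\prod_i\gamma_i^{\gamma_i}$. Both theorems rest on the following.

\begin{thmC}[cf.~Thm.~\ref{tC}]
For each root of unity $\zeta\neq c$ and each $n$ with $a\leq n<a+m$ there is a class $\xi_n(\zeta)\in\HM^{d+1}(X_\zeta,\QQ(n))$. If the order of $\zeta$ is large enough, its Beilinson regulator is nonzero.
\end{thmC}

We twist the cohomology of the total space by the logarithm sheaf, an infinitesimal version of $t^s$. The resulting mixed Tate motive has the Taylor coefficients of $\prod_i\Gamma(1+\gamma_is)$ as periods, as in the work of Bloch--Vlasenko \cite{BV} and Kerr \cite{Ke1} on Frobenius constants. It is split up to the first nonzero term $p_m\zeta(m)$ with $m$ odd, and this gives a motivic class with coefficients in the logarithm sheaf. Over a root of unity that sheaf splits, so the class breaks into $m$ classes of consecutive weights. This last step is the one that produces cyclotomic elements from the classical polylogarithm \cite{BD}.

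We prove nonvanishing only. We do not reach the rank predicted by Beilinson, we prove no formula for an $L$-value, and the dimension in Theorem B grows with $e$.

\subsection*{Outline of the paper}
The facts we need about motives are collected in \S\ref{S2}, and the geometry of the pencil is described in \S\ref{S3}. The classes are constructed in \S\ref{S4}, and their regulators are shown to be nonzero in \S\ref{S5}. For the Dwork pencil we compute the regulators in \S\ref{S6}, which lets us treat every root of unity. In \S\ref{S7} we find vectors $\gamma$ with $m$ large compared to $r$, and \S\ref{S8} completes the proof of Theorem B.

\section{Background on regulators and the logarithm sheaf}\label{S2}

All motives have rational coefficients. For $X$ a smooth projective $d$-fold over a subfield of $\CC$ and $2n>d+1$, the regulator is the map
$$\HM^{d+1}(X,\QQ(n))\to\mathrm{Ext}^1_{\mathrm{MHS}}(\QQ,H^d(X)(n))\to\frac{H^d(X,\CC)}{F^n+H^d(X,\RR(n))}.$$
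It is compatible with correspondences. We use two standard facts.
\begin{itemize}[leftmargin=1cm]
\item[(M1)] There are Hodge realization functors from constructible motives $\DM(S)$ to Saito's derived category of mixed Hodge modules \cite{Sa}, commuting with the six operations \cite{Tu}. On motivic cohomology they induce the first arrow above.
\item[(M2)] The triangulated category of mixed Tate motives over $\QQ$ has a $t$-structure \cite{Le}. Each object is the sum of its shifted cohomology objects, since $\HM^i(\QQ,\QQ(n))=0$ for $i\geq2$. On the heart, the Hodge realization is exact and fully faithful \cite[\S2]{DG}.
\end{itemize}
Thus if $A\in\DM(\QQ)$ is mixed Tate, every Hodge class in the $i$-th cohomology of its realization comes from a morphism $\QQ\to A[i]$.

Let $\mathcal K\in\DM(\mathbb G_{m,\QQ})$ be the Kummer extension of $\QQ(0)$ by $\QQ(1)$ defined by the coordinate $t$. Put $\LL_j=\mathrm{Sym}^{j-1}\mathcal K$, with graded pieces $\QQ(0),\dots,\QQ(j-1)$. Its Hodge realization is the bundle $\mathcal O[s]/(s^j)$, with $s$ of type $(-1,-1)$ and
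\begin{equation}\label{eLog}
\nabla=d+s\tfrac{dt}{t},\qquad\text{rational structure}\quad \QQ[\sigma]\,t^{-s},\qquad \sigma:=2\pi\ay s .
\end{equation}
We write $\LL_\infty$ for the inverse limit of these realizations. It is a local system of free $\QQ[[\sigma]]$-modules of rank one.

A root of unity $\zeta$ is trivial in $\QQ(\zeta)^\times\otimes\QQ$. So the fiber of $\mathcal K$ at $\zeta$ has a unique splitting, and
\begin{equation}\label{eSplit}
\zeta^*\LL_j=\QQ(0)\oplus\cdots\oplus\QQ(j-1)\quad\text{in }\DM(\QQ(\zeta)).
\end{equation}
In the realization this is the decomposition by powers of $s$, because $\zeta^{-s}\in\QQ[[\sigma]]$.

\section{The pencil attached to a gamma vector}\label{S3}

It is well known that these pencils realize hypergeometric local systems (see \cite{AG} and the references there). We need a specific compactification, so we derive what we use.

\subsection{A mixed Tate total space}
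The coordinate hyperplanes cut out a simple normal crossing divisor on $P=\{\sum x_i=0\}\subset\PP^{d+2}$. Let $U\subset P$ be its complement, and $\rho=\prod x_i^{\gamma_i}\colon U\to\Gm$. By repeatedly blowing up intersections of two boundary components \cite{Go}, we obtain $\overline\X\to P$ on which $\rho$ extends to a morphism to $\PP^1$. Let
$$\pi\colon\X\to\Gm$$
be the part over $\Gm$. It is a projective morphism defined over $\QQ$, and we put $X_t=\pi^{-1}(t)$.

\begin{lem}\label{lGeo}
\textup{(a)} The motive of $\X$ is mixed Tate over $\QQ$.

\textup{(b)} The restriction of $\pi$ to each stratum of $\X\setminus U$ is smooth.

\textup{(c)} The only critical point of $\pi$ is $x=\gamma$. It is nondegenerate, with critical value $c$.
\end{lem}

\begin{proof}
(a) The closed strata of $P$ are projective spaces. After a blow-up, each closed stratum is a projective bundle over an old stratum, or the blow-up of an old stratum along another. By induction all closed strata of $\overline\X$ have Tate motives. Since $\X$ is the complement of some boundary components, (a) follows from the Gysin triangles.

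(b) Consider a point of $P$ where exactly the $x_i$ with $i\in I\neq\emptyset$ vanish. We can choose analytic coordinates, including equations $z_i$ for these hyperplanes, in which $\rho=\prod_{i\in I}z_i^{\gamma_i}$. The logarithmic vector field $z_i\partial/\partial z_i$ lifts to $\overline\X$, is tangent to all strata, and multiplies $\rho$ by $\gamma_i\neq0$.

(c) The form $\sum\gamma_i\,dx_i/x_i$ vanishes at a point of $U$ exactly when all $\gamma_i/x_i$ are equal. The Hessian there is induced by the nondegenerate form $-\sum y_i^2/\gamma_i$ on $\gamma^\perp/\gamma$, where $\gamma^\perp=\{\sum y_i=0\}$. So it is nondegenerate.
\end{proof}

\subsection{The hypergeometric variation}
Write $\jmath\colon G=\Gm\setminus\{c\}\hookrightarrow\Gm$. Denote by $T_c$ the monodromy about $c$, and by $T_0$ and $T_\infty$ the monodromies along a small and a large counterclockwise circle. The local system $R^d\pi_*\CC$ on $G$ is semisimple, and $T_c-1$ has rank at most one on it by the Picard--Lefschetz formula. So at most one irreducible constituent has $T_c\neq1$. We get a canonical decomposition of $\QQ$-variations of Hodge structure
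\begin{equation}\label{eVW}
R^d\pi_*\QQ|_G=V\oplus W,
\end{equation}
where $W$ extends to a local system on $\Gm$, and $V$ is either zero or absolutely irreducible with $T_c\neq1$. Being canonical, \eqref{eVW} also holds for the $\ell$-adic sheaves over $\QQ$.

Let $q_0,q_\infty$ be the characteristic polynomials of $T_0,T_\infty$ on $V$. By Lemma \ref{lGeo}, all constituents of the cohomology of $\rho^{-1}(t)\subset U$ other than $V$ extend to $\Gm$. So they have the same eigenvalues at $0$ and $\infty$. In $\overline\X$, the open stratum of $\{x_i=0\}$ has Euler characteristic $(-1)^d$. That of an exceptional divisor is a $\Gm$-bundle, with Euler characteristic $0$. A'Campo's formula \cite{AC} at $0$ and $\infty$ therefore gives
\begin{equation}\label{eChar}
\frac{q_0(T)}{q_\infty(T)}=\frac{\prod_{\gamma_i>0}(T^{\gamma_i}-1)}{\prod_{\gamma_i<0}(T^{-\gamma_i}-1)} .
\end{equation}
The right side vanishes to order $\kappa$ at $T=1$, so $V\neq0$. An irreducible local system on $G$ with $\mathrm{rk}(T_c-1)=1$ is hypergeometric: $q_0$ and $q_\infty$ are coprime, and $T_0,T_\infty$ have one Jordan block per eigenvalue \cite[\S3]{BH}. Hence \emph{$T_0$ has one unipotent block, of size $\kappa$, and $T_\infty$ has none}. By the theory of limit mixed Hodge structures, $V$ has level at least $\kappa-1$.

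Part (b) of the next statement is the computation of the weight gap in \cite[Appendix~A]{GK}.

\begin{prop}\label{pV}
\textup{(a)} $\jmath_*V[-d]$ is a direct summand of $R\pi_*\QQ$ in the derived category of mixed Hodge modules. The cone of $\jmath_*V[-d]\to R\rho_*\QQ$ has locally constant cohomology sheaves on $\Gm$.

\textup{(b)} $H^q(\Gm,\jmath_*V)$ is zero for $q\neq1$, and is $\QQ(-a)$ for $q=1$.
\end{prop}

\begin{proof}
The first assertion is the decomposition theorem. The vanishing cycles of $R\pi_*\QQ$ have total dimension one, so the complementary summand has none. The cone of $R\pi_*\QQ\to R\rho_*\QQ$ is built from the direct images of the closed strata of $\X\setminus U$, which are smooth and proper over $\Gm$. This proves (a).

In (b), $H^0$ vanishes by irreducibility, $H^2$ vanishes because $\Gm$ is affine, and the Euler characteristic is $-\mathrm{rk}(T_c-1)=-1$. The residue at $0$ maps $H^1$ to the $T_0$-coinvariants of the limit mixed Hodge structure, twisted by $\QQ(-1)$. It is onto because $\mathbb A^1$ is affine. The coinvariants have weight $d+\kappa-1$, so $H^1$ has weight $d+\kappa+1=2a$.
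\end{proof}

\section{Lifting a Hodge class with the gamma function}\label{S4}

\subsection{The period computation}
Consider the finitely generated $\QQ[[\sigma]]$-modules
$$N=H^1(\Gm,\jmath_*V\otimes\LL_\infty),\qquad H=H^{d+1}(U,\rho^*\LL_\infty)/\text{torsion}.$$
They are inverse limits of mixed Hodge structures, on which $\sigma$ acts as a morphism of type $(-1,-1)$.\footnote{As $U$ is affine of dimension $d+1$, we have $H^{d+1}(U,\rho^*\LL_\infty)/\sigma^j=H^{d+1}(U,\rho^*\LL_j)$. The torsion is the kernel of a power of $\sigma$, hence a subobject.} By Proposition \ref{pV}(b), $N$ is free of rank one and $N/\sigma^j=H^1(\Gm,\jmath_*V\otimes\LL_j)$.

If $A$ is a local system on $\Gm$ with monodromy $T$, then $H^*(\Gm,A\otimes\LL_\infty)$ is killed by $\det(Te^{-\sigma}-1)\neq0$. So by Proposition \ref{pV}(a), the natural morphism $N\to H$ becomes an isomorphism after inverting $\sigma$. Hence $H$ is free of rank one, and for some $b\geq0$
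\begin{equation}\label{eNH}
N\cong\sigma^bH\cong H(b).
\end{equation}

We compute $H$ with one form and one cycle. The logarithmic form
$$\omega=\dlog\frac{x_1}{x_{d+2}}\wedge\cdots\wedge\dlog\frac{x_{d+1}}{x_{d+2}}$$
defines a class in $F^{d+1}H_\CC$. Let $\Delta\subset U(\RR)$ be the open simplex where $x_0=-1$ and $x_i>0$ for $i\geq1$. The local monodromies $e^{-\gamma_i\sigma}$ of $\rho^*\LL_\infty$ differ from $1$. So $\Delta$ has a regularization, a compact twisted cycle with coefficients in $\QQ((\sigma))$ \cite{AK}. It defines a $\QQ[[\sigma]]$-linear map $\lambda\colon H\to\QQ((\sigma))$.

The value $\lambda(\omega)$ is the Laurent expansion of the analytically continued Dirichlet integral $\int_\Delta\rho^s\omega$. By the reflection formula,
\begin{equation}\label{eDir}
\begin{split}
\pm\lambda(\omega)&=e^{\pi\ay\gamma_0s}\,\frac{\prod_{i\geq1}\Gamma(\gamma_is)}{\Gamma(-\gamma_0s)}\\
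&=-(2\pi\ay)^{d+1}\,\frac{e^{\gamma_0\sigma}-1}{\gamma_1\cdots\gamma_{d+2}\,\sigma^{d+2}}\,\prod_{i\geq0}\Gamma(1+\gamma_is).
\end{split}
\end{equation}
Since $p_1=0$, we have
\begin{equation}\label{eGam}
\prod_{i\geq0}\Gamma(1+\gamma_is)=\exp\Big(\sum_{k\geq2}\frac{p_k\,\zeta(k)}{k}(-s)^k\Big).
\end{equation}
The terms with $k$ even are rational multiples of $\sigma^k$. Those with $k$ odd and $k<m$ vanish.

\begin{prop}\label{pHodge}
There is a Hodge class $h\in H^1(\Gm,\jmath_*V\otimes\LL_m)(a)$ whose image in $H^1(\Gm,\jmath_*V)(a)$ is nonzero.
\end{prop}

\begin{proof}
Put $\varepsilon=(2\pi\ay)^{-d-1}\omega\in F^{d+1}H_\CC$. By \eqref{eDir} and \eqref{eGam},
$$\lambda(\varepsilon)=\sigma^{-d-1}u(\sigma)\,(1+O(\sigma^m))\qquad\text{with }u\in\QQ[[\sigma]]^\times .$$
In particular $\varepsilon\neq0$ and $\lambda$ is injective.

For $i\geq1$, the group $\sigma^iH/\sigma^{i+1}H$ is a quotient of $H^{d+1}(U)(i)$, on which $F^{d+1}$ vanishes. So $\varepsilon\notin\sigma H_\CC$, that is, $\varepsilon$ generates $H_\CC$ over $\CC[[\sigma]]$. It follows that $\lambda(H)=\sigma^{-d-1}\QQ[[\sigma]]$. Therefore $\varepsilon$ is congruent modulo $\sigma^m$ to the rational element $\lambda^{-1}(\sigma^{-d-1}u)$.

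The rank one Hodge structure $H/\sigma$ is a quotient of $H^{d+1}(U)$ with $F^{d+1}\neq0$, so it is $\QQ(-d-1)$. Thus $\varepsilon$ is a Hodge class in $(H/\sigma^m)(d+1)$ which generates this module. Now transport it by \eqref{eNH}. Reducing modulo $\sigma$ shows that $b=d+1-a$.
\end{proof}

\begin{rem}
The class does not lift to $\LL_{m+1}$. Indeed $\varepsilon$ spans $F^{d+1}$ of $H_\CC/\sigma^{m+1}$, while $p_m\zeta(m)/(2\pi\ay)^m$ is not real.
\end{rem}

\subsection{From the Hodge class to cycles}
Fix a splitting of $R\pi_*\QQ$ as in Proposition \ref{pV}(a). Then $h$ is a Hodge class in $H^{d+1}(\X,\pi^*\LL_m)(a)$. The direct image of $\pi^*\LL_m$ in $\DM(\QQ)$ is an iterated extension of Tate twists of the dual of the motive of $\X$. It is mixed Tate by Lemma \ref{lGeo}(a). By (M1) and (M2), $h$ comes from a class
$$\xi\in\mathrm{Hom}_{\DM(\X)}(\QQ,\pi^*\LL_m(a)[d+1])$$
defined over $\QQ$. Let $\zeta\neq c$ be a root of unity. Restricting $\xi$ to $X_\zeta$ and using \eqref{eSplit}, we obtain the classes
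\begin{equation}\label{eXi}
\xi_n(\zeta)\in\HM^{d+1}(X_\zeta,\QQ(n)),\qquad a\leq n<a+m .
\end{equation}
The Galois conjugates of $\xi_n(\zeta)$ are the classes attached to the conjugates of $\zeta$.

\section{Normal functions on the unit circle}\label{S5}

The classes \eqref{eXi} exist only at isolated points, but their regulators are interpolated by analytic functions on the circle $|t|=1$. To see this, apply the Hodge realization to $\xi$, push forward by $\pi$, project to the summand $\jmath_*V[-d]$, and restrict to $G$. The result is an extension of admissible variations of mixed Hodge structure
\begin{equation}\label{eE}
0\to V\otimes\LL_m(a)\to E\to\QQ(0)\to0,
\end{equation}
whose topological class is the restriction of $h$ to $G$. Let $E_0$ be its pushout along $\LL_m\to\QQ(0)$. The map $H^1(\Gm,\jmath_*V)\to H^1(G,V)$ is injective. So by Proposition \ref{pHodge}, the extension of real local systems underlying $E_0$ does not split.

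Write $\V=V\otimes\mathcal O$ and $D=\nabla_{t\,d/dt}$. Locally, lift $1\in\QQ(0)$ to a holomorphic section $e_F$ of $F^0E$ and to a flat rational section $e_\QQ$ of $E$, and expand
$$e_F-e_\QQ=\sum_{i=0}^{m-1}\nu_is^i,\qquad\nu_i\in\V .$$
By Griffiths transversality and \eqref{eLog}, with $\nu_{-1}=0$,
\begin{equation}\label{eODE}
D\nu_i+\nu_{i-1}\in F^{a+i-1}\V .
\end{equation}
Since $\kappa\geq2$, we have $2(a-1)>d$, and so
\begin{equation}\label{eFR}
F^n\V_t\cap V_{t,\RR}=0\qquad\text{for all }n\geq a-1 .
\end{equation}

On a small arc $I\subset G$ of the unit circle, let $R_i$ be the image of $\nu_i$ in $\V/(F^{a+i}+V_\RR(a+i))$. By \eqref{eFR}, this is a real-analytic section of a real-analytic vector bundle. The realization commutes with restriction to fibers. So \emph{at a root of unity $\zeta\in I$, the value $R_i(\zeta)$ is, up to sign, the $V$-component of the regulator of $\xi_{a+i}(\zeta)$}.

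\begin{prop}\label{pNV}
No $R_i$ vanishes identically on $I$.
\end{prop}

\begin{proof}
Suppose $R_i\equiv0$. Then $\nu_i=f+v$ on $I$, with $f$ and $v$ real-analytic sections of $F^{a+i}\V$ and $V_\RR(a+i)$. For $t=e^{\ay\theta}$ we have $D=-\ay\nabla_{\partial/\partial\theta}$. Hence $Df$ lies in $F^{a+i-1}\V$ and $Dv$ lies in $V_\RR(a+i-1)$. If $i>0$, then \eqref{eODE} gives $R_{i-1}\equiv0$. So we may assume $i=0$.

In this case \eqref{eODE} shows that $Dv$ lies in $F^{a-1}\V$, so $Dv=0$ by \eqref{eFR}. Thus $e_\QQ+v=e_F-f$ is a flat real lift of $1$ to $E_0$, lying in $F^0$ along $I$. By the identity theorem, all its analytic continuations lie in $F^0$. Two of them differ by an element of $F^a\cap V_\RR(a)=0$. So the lift is invariant under monodromy, and it splits the real local system of $E_0$. This is a contradiction.
\end{proof}

The zeros of the $R_i$ are therefore isolated, and there is an open arc on which none of them vanishes. Primitive roots of unity become equidistributed as their order grows. So every root of unity of large order has a conjugate in this arc, and we have proved

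\begin{thm}\label{tC}
For all but finitely many roots of unity $\zeta$, there is a complex embedding of $\QQ(\zeta)$ at which the regulator of each class $\xi_n(\zeta)$, $a\leq n<a+m$, has nonzero component in $V$.
\end{thm}

\section{The Dwork pencil: $K_6$ and $K_8$ of a quintic}\label{S6}

Now take $\gamma=(-M,1,\dots,1)$, with $M=d+2\geq3$. Then
$$\kappa=a=d+1,\qquad m=3,\qquad c=(-M)^{-M}.$$
By \eqref{eChar}, $V$ has rank $d+1$, the operator $T_0$ is a single unipotent block, and the eigenvalues of $T_\infty$ are the $M$-th roots of unity other than $1$.

\subsection{Passing to the hypersurface}
Put $t=(-\psi)^{-M}$. The formulas $x_0=-\psi\prod y_i$ and $x_i=y_i^M$ define a dominant rational map $Y_\psi\dashrightarrow X_t$. So $h^{d,0}(X_t)\leq1$, and since $V$ has level $d$, we get $F^d\V_t=H^{d,0}(X_t)$.

The closure of the graph of this map is flat over the curve $\{\psi\neq0,\ \psi^M\neq M^M\}$. Its fibers are correspondences, which induce a morphism of variations $g\colon V\oplus W\to H^d(Y_\psi)$ that is nonzero on $H^{d,0}$. On the $\psi$-line, $V$ remains irreducible, because it is semisimple and $T_0^M$ is a single Jordan block. It is not a constituent of $W$, because $T_c\neq1$. So $g$ is injective on $V$, and $g(V)\cap g(W)=0$. Consequently, a class on $X_t$ whose regulator has nonzero $V$-component is sent to a class on $Y_\psi$ with nonzero regulator.

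\subsection{The regulator periods}
Here $F^a\V=0$, so $e_F$ is unique. On the region $|t|>|c|$ there is also a unique single-valued choice of $e_\QQ$, as $T_\infty-1$ is invertible on $V\otimes\LL_3$ (compare \cite[\S4]{Ke2}). With these choices the $\nu_i$ are single-valued there, and \eqref{eODE} reads
$$D\nu_0\in F^d\V,\qquad D\nu_1=-\nu_0,\qquad D\nu_2=-\nu_1 .$$

We claim that $D\nu_0$ is a nonzero constant multiple of the relative form $\mu=\omega/\dlog\,t$. First, $\omega$ is regular on $\X$. Indeed, as a section of the log canonical bundle of $P$ it vanishes along $x_0=0$, and our blow-ups preserve the log canonical bundle. Every component of $\X\setminus U$ lies over $\{x_0=0\}$, since $\rho$ is a unit along it and $\gamma_0$ is the only negative exponent. So $\omega$ has no pole along such a component.

Next, by admissibility, $D\nu_0\otimes\frac{dt}t$ is a global logarithmic $1$-form on $G$ with values in $F^d\V$, and so is $\omega=\mu\otimes\frac{dt}t$. Such forms inject into $H^1(G,V_\CC)$ \cite{Zu}. The first represents the class of $E_0$ up to sign, and the class of the second comes from $H^{d+1}(\X)$. Both are thus nonzero elements of the line $H^1(\Gm,\jmath_*V_\CC)$, which proves the claim.

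The period of $\mu$ over the rational cycle $\delta$ vanishing at $t=0$ is a nonzero multiple of
$$\sum_{k\geq0}\frac{(Mk)!}{k!^M}\psi^{-Mk}=\frac1{2\pi\ay}\int\frac{\Gamma(-z)\Gamma(Mz+1)}{\Gamma(z+1)^{M-1}}(-\psi^{-M})^z\,dz .$$
As in \cite{COGP}, we continue it to $|\psi|<M$ by moving the contour to the left, past the poles $z=-k/M$. Up to a constant, the result is
$$\sum_{k\geq1}\sin^{M-1}\!\big(\tfrac{\pi k}M\big)\,g_k\,w^k,\qquad g_k=\frac{\Gamma(k/M)^M}{\Gamma(k)},$$
where $w$ is $\psi$ times a root of unity.

The function $f_i(w)=\langle\delta,\nu_i\rangle$ is a Laurent series in $w$. It has no exponents divisible by $M$, because $1+T_\infty+\cdots+T_\infty^{M-1}=0$ on $V$. Since $Dw^k=-\frac kMw^k$, we conclude that
\begin{equation}\label{ePer}
f_i(w)=C_i\sum_{k\geq1}\sin^{M-1}\!\big(\tfrac{\pi k}M\big)\,\frac{g_k}{k^{i+1}}\,w^k,\qquad C_i\neq0,\quad i=0,1,2 .
\end{equation}

\begin{thm}\label{tA}
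For every root of unity $\psi\in\CC$ and $n\in\{d+1,d+2,d+3\}$, the image of $\xi_n((-\psi)^{-M})$ in $\HM^{d+1}(Y_\psi,\QQ(n))$ has nonzero regulator.
\end{thm}

\begin{proof}
It suffices to show that $\nu_i(t)\notin V_\RR(a+i)$ whenever $|t|=1$. Suppose otherwise. Pairing with the monodromy translates of $\delta$, we find that the numbers $f_i(e^{2\pi\ay j/M}w)$, for $j$ modulo $M$, lie on one real line through $0$. Their discrete Fourier coefficients at $1$ and $-1$ then have the same absolute value. These coefficients are the parts of \eqref{ePer} with $k\equiv1$ and $k\equiv-1$ modulo $M$.

In both parts $|w|=1$, and the sine factors have the same absolute value, which we cancel together with $|C_i|$. Moreover $g_{M-1}\leq g_1$ and
$$\frac{g_{k+M}}{g_k}=\frac{(k/M)^M}{k(k+1)\cdots(k+M-1)}\leq\frac1{27}.$$
So the first part has absolute value at least $\frac{25}{26}g_1$. The second has absolute value at most $\frac{27}{26}\cdot\frac{g_{M-1}}{M-1}\leq\frac{27}{52}g_1$. This is a contradiction.
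\end{proof}

Applying this to all conjugates of $\psi$ gives Theorem A.

\section{A digression on sums of odd powers}\label{S7}

The last class in \eqref{eXi} has excess $m-r$. So we must make many odd power sums vanish while using few negative entries. This is a one-sided variant of the Prouhet--Tarry--Escott problem, and it is tractable because the number of positive entries is unrestricted.

\begin{prop}\label{pPTE}
For each $r\geq1$ there are arbitrarily long vectors $\gamma$ of nonzero integers, with exactly $r$ negative entries, such that $p_1=p_3=\cdots=p_{2r-1}=0$. They can be chosen so that $1$ is an entry and $-1$ is not.
\end{prop}

\begin{proof}
Put $v(x)=(x,x^3,\dots,x^{2r-1})\in\RR^r$. The vectors $v(1),\dots,v(r)$ are a basis of $\RR^r$. Let $\Lambda$ be the lattice they span, and $\mathcal P=\sum_b[0,1)v(b)$ its fundamental parallelepiped. A polynomial of degree $<2r$ has vanishing $2r$-th difference. So for every integer $x$, the vector $v(x)$ is an integer combination of $v(-r),\dots,v(r-1)$, and lies in $\Lambda$. For $\tau>0$, let $\delta_\tau$ be the diagonal map with $\delta_\tau v(x)=v(\tau x)$.

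Choose an integer $K$ such that $\delta_2\mathcal P$ is covered by the translates $\mathcal P+\sum_bn_bv(b)$ with integers $|n_b|\leq K$. We apply this at the scales $2^{h-1},\dots,2,1$ in turn. Since $\Lambda\cap\mathcal P=\{0\}$, we find that each element of $\Lambda\cap\delta_{2^h}\mathcal P$ has the form
$$\sum_{i=0}^{h-1}\sum_{b=1}^rn_{i,b}\,v(2^ib),\qquad|n_{i,b}|\leq K .$$
Put $w_h=(K+1)\sum_{i=0}^{h-1}\sum_bv(2^ib)$. Then each element of $\Lambda\cap(w_h+\delta_{2^h}\mathcal P)$ is a combination of these $v(2^ib)$ with \emph{positive} integer coefficients. As $h\to\infty$, the vectors $\delta_{2^{-h}}w_h$ tend to a limit $w_\infty$. Fix an interior point $y$ of $w_\infty+\mathcal P$.

The map $(\alpha_b)\mapsto\sum_bv(\alpha_b)$ is open near $(1,\dots,r)$, as its Jacobian there is a nonzero Vandermonde determinant up to a constant. So for large $\tau$ it takes the value $\sum_bv(b)+\delta_{1/\tau}y$ at a point with positive coordinates. Applying $\delta_\tau$, we get positive real numbers $\alpha_b,\beta_b$ with
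$$\textstyle\sum_{b=1}^rv(\alpha_b)-\sum_{b=1}^rv(\beta_b)=y .$$
Let $A_b=\lfloor2^h\alpha_b\rfloor$ and $B_b=\lfloor2^h\beta_b\rfloor$. For large $h$, the vector $\sum v(A_b)-\sum v(B_b)$ lies in $\Lambda\cap(w_h+\delta_{2^h}\mathcal P)$. It therefore equals $\sum\mu_{i,b}v(2^ib)$ with integers $\mu_{i,b}\geq1$. Let $\gamma$ consist of the numbers $-A_b$, the numbers $B_b$, and $\mu_{i,b}$ copies of each $2^ib$. This vector has all the stated properties, and more than $rh$ entries.
\end{proof}

\section{Large monodromy and unbounded excess}\label{S8}

It remains to check that the fibers over roots of unity have large Galois groups. Assume that $1$ is an entry of $\gamma$ and $-1$ is not; this includes the Dwork case.

By \eqref{eChar}, $\mathrm{tr}\,T_0\neq\mathrm{tr}\,T_\infty$ on $V$. So the two multisets of eigenvalues are not both stable under a common root of unity $\neq1$. Also, $T_0$ is not semisimple. These two facts exclude the imprimitive and the projectively finite cases in the classification of Beukers and Heckman \cite[Thms.~5.3, 5.8, 6.5]{BH}. Hence the identity component of the algebraic monodromy group of $V$ is $\mathrm{Sp}(V)$ for $d$ odd, and $\mathrm{SO}(V)$ for $d$ even. In the second case $\mathrm{rk}\,V\geq\kappa\geq3$, so the group is always semisimple.

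We use the following theorem of Dvornicich and Zannier \cite{DZ}, in which $\cyc$ is the field generated by all roots of unity. \emph{If $f\in\cyc[x,y]$ has positive degree in $y$, and $f(x^k,y)$ is irreducible for all $k\geq1$, then $f(\zeta,y)$ is irreducible over $\cyc$ for all but finitely many roots of unity $\zeta$.}

\begin{prop}\label{pGal}
Fix a prime $\ell$. For all but finitely many roots of unity $\zeta$, the Zariski closure of the image of $\mathrm{Gal}(\overline\QQ/\cyc)$ in $\mathrm{GL}(V_{\zeta,\ell})$ contains $\mathrm{Sp}(V_{\zeta,\ell})$ or $\mathrm{SO}(V_{\zeta,\ell})$.
\end{prop}

\begin{proof}
Let $\Pi^{\mathrm{geo}}$ be the geometric $\ell$-adic monodromy group of $V$, and $\Pi'$ the closed normal subgroup generated by $T_c$. The quotient is procyclic. It is finite, say of order $\mathsf n$, because the Lie algebra of $\Pi^{\mathrm{geo}}$ is semisimple. After the base change $t=x^{\mathsf n}$ the geometric monodromy group is $\Pi'$, and it stays $\Pi'$ after any further base change $x\mapsto x^k$.

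Let $\Pi\supset\Pi'$ be the monodromy group on the $x$-line over $\cyc$. A root of unity $x$ gives a decomposition group $\Pi_x$ with $\Pi_x\Pi'=\Pi$. If $\Pi_x\neq\Pi$, then $\Pi_x$ lies in a maximal open subgroup $\Pi_0$, and $\Pi_0\Pi'=\Pi$. The cover defined by $\Pi_0$ has degree $>1$, stays geometrically irreducible under all base changes $x\mapsto x^k$, and has a $\cyc$-point over $x$. For given $\Pi_0$ this happens for only finitely many $x$, by \cite{DZ}. A compact $\ell$-adic Lie group has finitely many maximal open subgroups. So $\Pi_x=\Pi\supset\Pi'$ for all but finitely many $x$.
\end{proof}

\begin{thm}\label{tB}
Let $e\geq1$, and let $\gamma$ be any sufficiently long vector given by Proposition \ref{pPTE} with $r=e$. For all but finitely many roots of unity $\zeta$, the variety $X_\zeta$, the summand $V_\zeta$ and the classes $\xi_n(\zeta)$ with $d+1\leq n\leq d+1+e$ satisfy \textup{(a)} and \textup{(b)} of Theorem B, at a suitable complex embedding of $\QQ(\zeta)$.
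\end{thm}

\begin{proof}
We have $a=d+2-e\leq d+1$ and $m\geq2e+1$, so $a+m>d+1+e$. Thus (a) follows from Theorem \ref{tC}. The level of $V$ is at least $\kappa-1=d+2-2e$, and the rest of (b) is Proposition \ref{pGal}.
\end{proof}

\begin{rem}\label{rInd}
Let $\zeta$ be as in Theorem \ref{tB}, and let $Z$ be a smooth projective variety over $\overline\QQ$ of dimension less than $\kappa-1$. A correspondence from $Z$ to $X_\zeta$ induces maps $H^i(Z)(j)\to V_\zeta$. A nonzero such map would be surjective, since $V_{\zeta,\ell}$ is irreducible under every open subgroup of the Galois group. But $H^i(Z)$ has smaller level than $V_\zeta$, so these maps vanish. Hence $\xi_n(\zeta)$ is not a sum of classes transferred from such varieties $Z$. The same argument applies to the quintics $Y_\psi$. For all but finitely many roots of unity $\psi$, the classes of Theorem A in $K_6$ and $K_8$ are detected on a summand with monodromy containing $\mathrm{Sp}_4$, and do not come from points, curves or surfaces.
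\end{rem}

\begin{thebibliography}{COGP}

\bibitem[AG]{AG} A.~Abdelraouf and G.~Gugiatti, \emph{Geometric realisation of hypergeometric local systems}, arXiv:2602.14204.

\bibitem[AC]{AC} N.~A'Campo, \emph{La fonction z\^eta d'une monodromie}, Comment. Math. Helv. 50 (1975).

\bibitem[AK]{AK} K.~Aomoto and M.~Kita, \emph{Theory of hypergeometric functions}, Springer, 2011.

\bibitem[Be1]{Be1} A.~Beilinson, \emph{Higher regulators and values of $L$-functions}, J. Soviet Math. 30 (1985).

\bibitem[Be2]{Be2} A.~Beilinson, \emph{Higher regulators of modular curves}, Contemp. Math. 55 (1986).

\bibitem[BD]{BD} A.~Beilinson and P.~Deligne, \emph{Interpr\'etation motivique de la conjecture de Zagier reliant polylogarithmes et r\'egulateurs}, Proc. Sympos. Pure Math. 55, Part 2 (1994).

\bibitem[BCM]{BCM} F.~Beukers, H.~Cohen and A.~Mellit, \emph{Finite hypergeometric functions}, Pure Appl. Math. Q. 11 (2015).

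\bibitem[BH]{BH} F.~Beukers and G.~Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989).

\bibitem[BV]{BV} S.~Bloch and M.~Vlasenko, \emph{Gamma functions, monodromy and Frobenius constants}, Commun. Number Theory Phys. 15 (2021).

\bibitem[BLN]{BLN} F.~Brunault, D.~Lilienfeldt and Y.~Nemoto, \emph{Elements in $K_4$ and regulator maps of Fermat curves}, arXiv:2606.24532.

\bibitem[COGP]{COGP} P.~Candelas, X.~de la Ossa, P.~Green and L.~Parkes, \emph{A pair of Calabi--Yau manifolds as an exactly soluble superconformal theory}, Nuclear Phys. B 359 (1991).

\bibitem[dJ]{dJ} R.~de Jeu, \emph{On $K_4^{(3)}$ of curves over number fields}, Invent. Math. 125 (1996).

\bibitem[DG]{DG} P.~Deligne and A.~Goncharov, \emph{Groupes fondamentaux motiviques de Tate mixte}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).

\bibitem[De]{De} C.~Deninger, \emph{Higher regulators and Hecke $L$-series of imaginary quadratic fields I}, Invent. Math. 96 (1989).

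\bibitem[DK]{DK} C.~Doran and M.~Kerr, \emph{Algebraic $K$-theory of toric hypersurfaces}, Commun. Number Theory Phys. 5 (2011).

\bibitem[DZ]{DZ} R.~Dvornicich and U.~Zannier, \emph{Cyclotomic Diophantine problems (Hilbert irreducibility and invariant sets for polynomial maps)}, Duke Math. J. 139 (2007).

\bibitem[GK]{GK} V.~Golyshev and M.~Kerr, \emph{The arithmetic of Calabi--Yau motives and mobile higher regulators}, arXiv:2409.19549.

\bibitem[Go]{Go} R.~Goward, \emph{A simple algorithm for principalization of monomial ideals}, Trans. Amer. Math. Soc. 357 (2005).

\bibitem[Ke1]{Ke1} M.~Kerr, \emph{Unipotent extensions and differential equations (after Bloch--Vlasenko)}, Commun. Number Theory Phys. 16 (2022).

\bibitem[Ke2]{Ke2} M.~Kerr, \emph{Three vignettes on hypergeometric normal functions}, arXiv:2602.04128.

\bibitem[La]{La} M.~Lal\'in, \emph{An algebraic integration for Mahler measure}, Duke Math. J. 138 (2007).

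\bibitem[Le]{Le} M.~Levine, \emph{Tate motives and the vanishing conjectures for algebraic $K$-theory}, in ``Algebraic $K$-theory and algebraic topology'', Kluwer, 1993.

\bibitem[Sa]{Sa} M.~Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).

\bibitem[Tr]{Tr} T.~H.~Trieu, \emph{The Mahler measure of exact polynomials and special $L$-values of $K3$ surfaces}, arXiv:2412.00893.

\bibitem[Tu]{Tu} S.~Tubach, \emph{On the Nori and Hodge realisations of Voevodsky motives}, arXiv:2309.11999.

\bibitem[ZuI]{ZuI} I.~J.~Zucker, \emph{On the series $\sum_{k=1}^\infty\binom{2k}{k}^{-1}k^{-n}$ and related sums}, J. Number Theory 20 (1985).

\bibitem[Zu]{Zu} S.~Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. 109 (1979).

\end{thebibliography}

\end{document}
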